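\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\B}{{\cal B}}
\newcommand{\Num}{\mbox{\sf num}}
\newcommand{\Key}{\mbox{\sf key}}
\newcommand{\Rank}{\mbox{\sf rank}}
\newcommand{\Select}{\mbox{\sf select}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\Large Static Dictionaries within One Bit of Optimal Space,\\ with Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Any representation of the $n$-element subsets of $\{0,\ldots,m-1\}$ needs $\B(n,m)=\lceil\lg\binom mn\rceil$ bits. We show that for all $m\ge4n^2$, one further bit is enough to answer membership queries deterministically with $O(1)$ cell probes in the worst case. The best previous bound with this query time, due to Hu, Liang, Yu, Zhang and Zhou, was $\B(n,m)+(\lg n)^{O(1)}$ bits, for polynomial universes. In the same space and time, our structure:
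\begin{itemize}
\item evaluates a bijection between the set and $\{0,\ldots,n-1\}$, in both directions, and
\item extends to keys with associated values, again within one bit of the minimum.
\end{itemize}
The proof has two parts. The first distributes exactly $n$ items among buckets so that the loads are multinomial, although each item is located by $O(1)$ probes. The second uses perfect randomized encodings to recover the space that this ambiguous description would otherwise waste.
\end{abstract}

\section{Introduction}

The static {\it dictionary\/} problem is to store a set $S$ of $n$ keys from $[m]=\{0,\ldots,m-1\}$ so that one can quickly decide whether a given $x$ belongs to $S$. Counting shows that $\B(n,m)=\lceil\lg\binom mn\rceil$ bits are necessary.\footnote{Logarithms written $\lg$ are binary.} Space used beyond this is called {\it redundancy}. Since the work of Yao \cite{Yao} and of Fredman, Koml\'os and Szemer\'edi \cite{FKS}, a basic question has been how much redundancy is forced by constant query time.

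Brodnik and Munro \cite{BM} made the redundancy $o(\B(n,m))$, and Pagh \cite{Pagh} reduced it to $o(n)+O(\lg\lg m)$. Raman, Raman and Rao \cite{RRR} matched this bound while supporting $\Rank$ and $\Select$, that is, conversion between a key and its position in sorted order. They also removed the $O(\lg\lg m)$ term in the cell probe model, and so answered a question of Fich and Miltersen \cite{FM}. P\u{a}tra\c{s}cu \cite{Pat} replaced $o(n)$ by $n/(\lg n)^c$ for any constant $c$.

Yu \cite{Yu} obtained redundancy $(\lg n)^{O(1)}+O(\lg\lg m)$ with constant {\it expected\/} query time. Apart from its random bits his structure is within one bit of optimal, but some queries take polylogarithmic time. Hu, Liang, Yu, Zhang and Zhou \cite{HLYZZ} achieved constant worst-case time with redundancy $(\lg n)^{O(1)}$ in the cell probe model, for $2n\le m\le n^{O(1)}$. No nontrivial lower bound is known in this model (see \cite{Yu}). It has thus remained unclear whether worst-case constant time forces a redundancy that grows with $n$. We show that in large universes it does not.

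\subsection{Our results}

We work in the {\it cell probe\/} model \cite{Yao} with words of $w=\lceil\lg m\rceil$ bits. Time is the number of words read, and the query algorithm may depend arbitrarily on $n$ and $m$.

\subsubsection{Numbered dictionaries}

A {\it numbered dictionary\/} for $S$ fixes some bijection between $S$ and $[n]$, and supports the following operations with $O(1)$ probes in the worst case:
\begin{description}
\item[$\Num(x)$] Return the number assigned to $x$ if $x\in S$, and $-1$ otherwise.
\item[$\Key(i)$] Return the element of $S$ whose number is $i$.
\end{description}
These are the operations of the indexable dictionaries of \cite{RRR}, except that the data structure chooses the order of the keys. Our main result (Theorem~\ref{main}) is a deterministic numbered dictionary that, for all $m\ge n^2$, uses
\[
\left\lceil\lg\binom mn+\frac{3.7\,n^2}{m}+O\!\left(\frac1{\lg m}\right)\right\rceil
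\]
bits. This is at most $\B(n,m)+4$, and at most $\B(n,m)+1$ when $m\ge4n^2$. The universe may be arbitrarily large compared with $n$.

The result is narrower than those of \cite{Yu,HLYZZ} in two respects. It does not cover $m<n^2$, and we do not give a word RAM implementation.

\subsubsection{Applications}

Storing a value from $[\sigma]$ with each key needs $\lceil\lg\binom mn+n\lg\sigma\rceil$ bits. For $m\ge4n^2$ we again need only one more (Corollary~\ref{values}). Dodis, P\u{a}tra\c{s}cu and Thorup \cite{DPT} showed that an array can be stored without redundancy and accessed in constant time. Up to one bit, the same therefore holds for a sparse table.

\subsection{Techniques used}

As in earlier work, we cut the universe into buckets that hold $w^{O(1)}$ keys on average. Two costs of order $\lg n$ then have to be avoided. The bucket sizes add up to exactly $n$, and a code that treats them as independent loses about $\frac12\lg n$ bits. A hash function that works for most sets needs about $\lg n$ bits of seed to work for all of them.

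Our queries never learn the size of a bucket. We introduce $n$ {\it units}, each of which will carry one key. A unit's bucket can be found with $O(1)$ probes, and only $w^{O(1)}$ units can ever land in a given bucket. A bucket lists a key for each of these candidates. A query finds the candidate listed with its key and checks whether that unit has landed there.

The main difficulty is to make the loads multinomial. When the units under a tree node are split between its children, the correct law of the split depends on all the splits above it. We choose the bulk of each split independently of the ancestors, and correct it by moving only $w^{O(1)}$ units, which then travel to random buckets. That so small a correction might suffice is suggested by the coupling of Koml\'os, Major and Tusn\'ady \cite{KMT}. We obtain it by matching moments, separately for each ancestor.

A set now has many descriptions, and we store other data in the choice among them. This is bits-back coding \cite{FH}, and Yu \cite{Yu} uses a related device. The data stored in this way can be recomputed by formulas of size $w^{O(1)}$, which is too slow for a query. The perfect randomized encodings of Applebaum, Ishai and Kushilevitz \cite{AIK} reduce the cost to $O(1)$ probes at no cost in space. This step can be seen as a nonlinear counterpart of augmented retrieval \cite{HLYZZ,HKLYZZ}, where plainly stored data helps to evaluate linear functions.

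We also use the fractional lengths of \cite{Pat,DPT,Yu}, and we treat atypical sets separately, as in \cite{Yu}.

\subsection{Organization of the paper}

Section~2 collects building blocks. Section~3 shows how to distribute the units. Section~4 uses this to represent typical sets, and Section~5 extends the representation to all sets. Section~6 adds values and discusses optimality, and Section~7 lists open problems.

\section{Preliminaries}

We assume that $w$ is larger than a suitable constant. Otherwise a query may read the whole of an optimal encoding. Put $\eps=2^{-2w}$, and write $x\lesssim y$ for $x\le(1+w^{O(1)}\eps)y$. We will incur at most $nw^{O(1)}$ such factors, with $n=O(2^{w/2})$, so their product is $1+O(2^{-w})$.

\subsection{Combining representations}

A {\it representation\/} of a finite set $X$ with {\it volume\/} $W$ is an injection from $X$ to $[W]$. A probe reads $w$ consecutive bits of the resulting integer, and the space used is $\lceil\lg W\rceil$ bits. The next lemma is a version of tools from \cite{Pat,DPT,Yu}.

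\begin{lemma}\label{combine}
Let $X_1,\ldots,X_s$ have representations of volumes $W_1,\ldots,W_s$.
\begin{enumerate}
\item[(a)] Their product has a representation of volume $(1+O(\eps))^s\prod W_i$.
\item[(b)] If $s\le2^{O(w)}$, their disjoint union has a representation of volume at most $(1+\eps)\sum W_i$, in which the index $i$ can be read with $O(1)$ probes.
\end{enumerate}
In both cases a probe to a component can be simulated with $O(1)$ probes.
\end{lemma}

\begin{proof}
(a) At the cost of a factor $1+\eps$, write each component as a leading digit of range at most $2/\eps$ followed by plain bits. Store the plain bits at fixed positions. Merge the leading digits into digits $a_i\in[A_i]$ with $\eps^{-2}\le A_i\le2\eps^{-3}$, except that the last may be smaller.

Let $Z_1=1$. For each digit but the last, let $l_i$ be least with $2^{l_i}\ge Z_i/\eps$, and put $B_i=\lfloor2^{l_i}/Z_i\rfloor$ and $Z_{i+1}=\lceil A_i/B_i\rceil$. A field of $l_i$ bits stores $a_i\bmod B_i$ together with the previous carry, which lies in $[Z_i]$. The next carry is $\lfloor a_i/B_i\rfloor$. The last carry and the last digit form the leading digit of the result. Every $a_i$ is determined by two fields. Since $B_i$ and $A_i/B_i$ are $\Omega(1/\eps)$, we have $2^{l_i}Z_{i+1}\le(1+O(\eps))Z_iA_i$, and these inequalities telescope.

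(b) Let $l=\max\{0,\lfloor\lg(\eps\sum W_i/s)\rfloor\}$. Round each $W_i$ up to a multiple of $2^l$ and place the ranges one after another. The low $l$ bits of a code are unchanged. The other $O(w)$ bits determine $i$ and the rest of the code.
\end{proof}

\subsection{Short sequences and small sets}

In this subsection the number of probes is a constant that depends on the exponents in the bounds $w^{O(1)}$. Let $b=\lfloor w^{1/3}\rfloor$. The first lemma follows the augmented B-trees of \cite{Pat}.

\begin{lemma}\label{seq}
Consider sequences $\sigma_1,\ldots,\sigma_N$ of non-negative integer vectors of dimension at most $b$ with a prescribed sum, where $N$ and all entries are $w^{O(1)}$. Let position $i$ also carry an object represented with volume $W_i(\sigma_i)$, which is $0$ if $\sigma_i$ is forbidden. There is a representation of volume $\lesssim\sum_\sigma\prod_iW_i(\sigma_i)$ in which $O(1)$ probes suffice to compute a prefix sum, to find the first prefix in which a given coordinate reaches a given value, or to probe an attached object.
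\end{lemma}

\begin{proof}
Build a tree of degree $b$ and constant depth over the positions. At each node, the sums of the children take $O(b^2\lg w)=O(w)$ bits. Apply Lemma~\ref{combine}(b) over their possible values, and Lemma~\ref{combine}(a) to the children. Each operation follows one path from the root.
\end{proof}

\begin{corollary}\label{labels}
Let $K=\kappa+s\le w^{O(1)}$. The strings with $\kappa$ zeros and one copy of each of $1,\ldots,s$ have a representation of volume $\lesssim K!/\kappa!$. With $O(1)$ probes one can read a symbol, locate a given occurrence of a symbol, or count the symbols of a prefix that lie in a given interval.
\end{corollary}

\begin{proof}
Use a wavelet tree of degree $b$ \cite{FMMN}, which has constant depth. Each node holds a string over $[b]$ with prescribed letter counts. Store it by Lemma~\ref{seq}, with letters written as unit vectors. The numbers of possible strings at the nodes multiply to $K!/\kappa!$.
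\end{proof}

Yu \cite{Yu} proves a statement like the next one for rank queries. We include a proof because we also need $\Select$.

\begin{lemma}\label{small}
Let $K\le w^{O(1)}$ and $2^{w/3}\le V\le2^{w+1}$. The $K$-element subsets of $[V]$ have a numbered dictionary of volume $\lesssim V^K/K!$ in which the keys are numbered in increasing order.
\end{lemma}

\begin{proof}
Assume $K\ge1$. Cut $[V]$ into blocks of length $2^\lambda$, the last possibly shorter, with $\lambda$ chosen below. Suppose a block contains $k\ge1$ keys, viewed as $\lambda$-bit strings in increasing order. Pair consecutive keys, starting from either the first or the second, so as to maximize the total length $\sigma$ of the common prefixes within pairs. The common prefixes of all consecutive keys then have total length at most $2\sigma$.

If $k\lg w+\sigma\le3w$, list for each key its shortest prefix that no other key shares. This list takes $O(w)$ bits. Given the list, the keys range independently over the extensions of their prefixes. By Lemma~\ref{combine}, the volume of this case is $\lesssim V_j^k/k!$, where $V_j$ is the length of the block. Both operations take $O(1)$ probes.

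Otherwise write out the keys, omitting the common prefix from the second key of each pair. Add the choice of pairing and a table of starting positions. Also add a minimal perfect hash function of $O(k+\lg w)$ bits with constant evaluation time \cite{SS,HT}, and a table from hash values to ranks. This takes at most $k\lambda-\sigma+ck\lg w$ bits for a constant $c$, and again supports both operations. Let $r(k)=\sum_\sigma2^{k\lambda-\sigma}w^{ck}$, summed over the values $\sigma\le Kw$ in this case, and let $R(z)=\sum_{k=1}^Kr(k)z^k$.

Take $\lambda$ largest with $2^\lambda K/V\le w^{-c-1}$. The number $p$ of blocks is $w^{O(1)}$, and $R(K/V)\le K(Kw+1)2^{-3w}\le\eps$. Combine the blocks by Lemma~\ref{seq}. Writing $[z^K]$ for coefficient extraction, the volume is
\[
\lesssim[z^K]\prod_j\bigl(e^{V_jz}+R(z)\bigr)\le[z^K]\,e^{Vz}(1+R(z))^p\le\frac{V^K}{K!}\bigl(1+R(K/V)\bigr)^p\lesssim\frac{V^K}{K!}.\qedhere
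\]
\end{proof}

\subsection{Formulas and randomized encodings}

Comparison, division with remainder, and iterated sums and products of binary integers all have Boolean formulas of polynomial size \cite{BCH}. So does an iterated product of polynomials in two variables with non-negative coefficients and polynomially bounded degrees, by substituting large powers of two for the variables.

The following is the theorem of Applebaum, Ishai and Kushilevitz that such functions have {\it perfect\/} randomized encodings of locality four. Perfect encodings are balanced and stretch-preserving, which gives the bijection stated here.

\begin{lemma}[\cite{AIK}]\label{aik}
Let $f$ be a Boolean function with a formula of size $s$. There are $l\le s^{O(1)}$, a function $F(x,y)\in\{0,1\}^{l+1}$ of $x$ and $y\in\{0,1\}^l$, and a function $\mathrm{Dec}:\{0,1\}^{l+1}\to\{0,1\}$, such that:
\begin{enumerate}
\item each bit of $F(x,y)$ depends on at most four bits of $(x,y)$, and
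\item for every $x$, the map $y\mapsto F(x,y)$ is a bijection onto $\{t:\mathrm{Dec}(t)=f(x)\}$.
\end{enumerate}
\end{lemma}

\section{Distributing units among buckets}\label{sec:units}

Let $\beta\ge100$ be a constant, to be fixed in Section~\ref{sec:store}. In this section and the next, assume that $n\ge w^{\beta+1}$ and $n^2\le200m$.

Let $H$ be the largest integer for which $\mu=n/(2^H+1)$ is at least $w^\beta$, so that $\mu<2w^\beta$. Round $m$ up to a multiple of $2(2^H+1)$, keeping $w$ unchanged. This multiplies $m^n/n!$ by $1+O(1/w)$. Cut $[m]$ into $2^H+1$ intervals of even length $V=m\mu/n$. The first is the {\it reserve}. The others are {\it buckets}, and form the leaves of a complete binary tree of height $H$.

A node $v$ of height $h$ covers an interval $I_v$, which on average contains $\mu_h=2^h\mu$ keys. We call $S$ {\it typical\/} if
\[
\bigl|\,|S\cap I|-n|I|/m\,\bigr|\le w\sqrt{n|I|/m}
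\]
whenever $I$ is the reserve or the interval of a non-root node. The inequality then holds for the root too.

\subsection{Imitating a binomial split}

Let $b_M(x)=2^{-M}\binom Mx$, let $\delta_0$ be the unit mass at $0$, and let $*$ denote convolution on the integers. Fix a height $h$, and put
\[
D=w^3,\qquad L=2D^2+1,\qquad E=w^{25},\qquad Q=\lfloor\sqrt{\mu_h}/w^{16}\rfloor .
\]
Note that $Q\ge w^{34}$. Let $\gamma$ be the law of $Qd+Ee$, where $d\in[L]$ and $e\in\{0,1\}$ are uniform and independent.

Call a law $\zeta$ {\it admissible\/} if a variable $Z$ with this law satisfies $|Z|\le Q/2$, $|\Ex Z|\le1$ and $\Ex Z^2=O(w^2\sqrt{\mu_h})$. Such a $Z$ may be far larger than $E$. Its effect can nevertheless be imitated by correlating $e$ with $d$.

\begin{lemma}\label{moments}
For every admissible $\zeta$ there is a function $\xi:[L]\to[-\frac14,\frac14]$ with the following property. If $d$ is uniform and $\Pr[e=1\mid d]=\frac12+\xi(d)$, then the law $\alpha$ of $Qd+Ee$ has the same moments of orders $0,\ldots,D$ as $\gamma*\zeta$.
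\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the maximum norm on $I=[0,Q(L-1)]$. For a polynomial $u$ of degree at most $D$, Markov's inequality for derivatives gives $\|u'\|\le2D^2\|u\|/|I|=\|u\|/Q$. By Taylor's formula, $|u|\le3\|u\|$ at all points within distance $Q$ of $I$.

Let $p$ have degree at most $D$, and let $Y\sim\gamma$ and $Z\sim\zeta$ be independent. Put $\varphi(p)=\Ex[p(Y+Z)-p(Y)]$ and $q(y)=p(y+E)-p(y)$. Expanding to second order,
\[
|\varphi(p)|\le3(1+\Ex Z^2/Q)\|p'\|=O(w^{18})\|p'\|,\qquad
\|q-Ep'\|\le\frac{3E^2}{2Q}\|p'\|\le\frac E2\|p'\|.
\]
Every point of $I$ is within $Q/2$ of some $Qd$ with $d\in[L]$. Hence $\max_d|q(Qd)|\ge\|q\|/2\ge E\|p'\|/4$. Since $E/L=\Omega(w^{19})$, it follows that
\[
|\varphi(p)|\le\frac1{4L}\sum_{d\in[L]}|q(Qd)|.
\]
By the Hahn--Banach theorem there is $\xi$ with $|\xi|\le\frac14$ and $\varphi(p)=\frac1L\sum_d\xi(d)q(Qd)$ for all such $p$. The right side is exactly the change in $\Ex\,p(Qd+Ee)$ caused by the bias $\xi$.
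\end{proof}

Adding one wide variable turns equality of moments into approximate equality of probabilities.

\begin{lemma}\label{wide}
Let $M$ and $A$ be integers with $\mu_h/2\le M\le2\mu_h$ and $0\le A\le w$. There is a function $\nu\ge0$ of total mass at most $1+2^{-D}$, supported on the window $|x-M/2|\le w^2\sqrt M$, with the following property. For all admissible $\zeta_1,\ldots,\zeta_A$, and the laws $\alpha_1,\ldots,\alpha_A$ given by Lemma~\ref{moments},
\[
\|\nu*\alpha_1*\cdots*\alpha_A-b_M*\zeta_1*\cdots*\zeta_A\|_\infty\le2^{-D}.
\]
\end{lemma}

\begin{proof}
Put $R=2wQL=O(\sqrt M/w^9)$ and $\eta=\delta_0-\gamma^{*A}$, which is supported on $[0,R]$. Let
\[
\nu_0=\sum_{k=0}^{D-1}\eta^{*k}*b_M ,
\]
and let $\nu$ be the restriction of $\nu_0$ to the window. The total mass of $\nu_0$ is $1$. We have $\|\eta^{*k}\|_1\le2^k$ and $DR\le\sqrt M$, so Hoeffding's inequality gives $\|\nu-\nu_0\|_1\le2^De^{-w^4}\le8^{-D}$.

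To see that $\nu\ge0$, extend $b_M$ analytically by the gamma function, and let $\psi=\Gamma'/\Gamma$. For complex $z$ with $|z-M/2|\le2w^2\sqrt M$, the logarithmic derivative of $b_M$ is $\psi(M-z+1)-\psi(z+1)=O(w^2/\sqrt M)$. So for $x$ in the window, $|b_M|\le2b_M(x)$ on the disc of radius $\sqrt M/w^3\ge5DR$ about $x$. If an analytic function $G$ is bounded by $C$ on a disc, Cauchy's estimate bounds $G'$ by $C/(4R)$ once the radius is reduced by $4R$. Hence $|\eta*G|\le C/4$ once the radius is reduced by $5R$. By induction $|(\eta^{*k}*b_M)(x)|\le2\cdot4^{-k}b_M(x)$, and so $\nu_0(x)\ge b_M(x)/3$.

For the error bound, suppose that a signed measure $\tau$ has Fourier transform satisfying $|\hat\tau(\theta)|\le2(R|\theta|)^D$. On $[-\pi,\pi]$ we have $|\hat b_M(\theta)|\le e^{-M\theta^2/8}$, so Fourier inversion gives
\[
\|\tau*b_M\|_\infty\le2(4DR^2/M)^{D/2}\le16^{-D}.
\]
This applies to $\tau=\eta^{*D}$. It also applies to $\tau=\alpha_a-\gamma*\zeta_a$, a difference of two laws on $[-R,R]$ with equal moments up to order $D$. Replacing $\nu$ by $\nu_0$, and then each $\alpha_a$ in turn by $\gamma*\zeta_a$, therefore costs at most $8^{-D}$ each time. Finally $\nu_0*\gamma^{*A}=b_M-\eta^{*D}*b_M$. The total error is at most $(w+2)8^{-D}$.
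\end{proof}

\subsection{The routing scheme}\label{sec:route}

Fix the number $n_0=\mu\pm w\sqrt\mu$ of keys in the reserve, and let $n'=n-n_0$. We create $n'$ units, of three kinds. Let $v$ be an internal node of height $h$ with $A_v=H-h$ proper ancestors.
\begin{itemize}
\item The node $v$ owns a {\it pool\/} of $P_h=4\lceil w^2\sqrt{\mu_h}\,\rceil$ units, indexed from $0$.
\item For each proper ancestor $a$, the node $v$ owns a batch of $E$ {\it tokens}.
\item The units not owned by any node are {\it fixed}, and are also indexed from $0$.
\end{itemize}
A unit with index $j$ {\it descends\/} from a node by turning left or right according to the bits of $j$, least significant first. Fixed units descend from the root. A unit owned by $v$ will always land under $v$.

Let $M_v$ count the fixed units under $v$ together with the units owned by $v$ and its descendants. Up to $\pm1$, this is $2^{h-H}$ times the number of units not owned above height $h$. Hence
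\begin{equation}\label{static}
M_v=2^{h-H}n'-\sum_{h'>h}2^{h-h'}\bigl(P_{h'}+(H-h')E\bigr)\pm1=\mu_h+O(w^2\sqrt{\mu_h}).
\end{equation}
The case $h=0$ shows that there are enough units. If $v_0$ and $v_1$ are the left and right children of $v$, then $|M_{v_0}-M_{v_1}|\le1$ and $M_v=M_{v_0}+M_{v_1}+P_h+A_vE$.

The node $v$ stores $r_v\in[2^{4w}]$ and, for each proper ancestor $a$, a pair $d_{v,a}\in[L]$, $u_{v,a}\in[2^{4w}]$. Together these have $\Omega_v=2^{4w}(L2^{4w})^{A_v}$ possible values. We store the $d_{v,a}$ by Lemmas~\ref{seq} and~\ref{combine}(b), so that their sum can be read with $O(1)$ probes. Each token owned by $v$ stores a {\it path\/} of $h-1$ bits. All of these are the {\it routing cells}. They are interpreted as follows.

\paragraph{Pools.} Take $\nu$ from Lemma~\ref{wide} with $M=M_v$ and $A=A_v$. Assign to each integer $x$ a set of $\lceil2^{4w}\nu(x)/(1+2\eps)\rceil$ values of $r_v$, and write $x(r_v)=x$ for these values. There is room to make the sets disjoint. Unassigned values are never used. Put
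\[
J_v=x(r_v)+Q\sum_ad_{v,a}-M_{v_0}.
\]
Then $|J_v-P_h/2|\le w^2\sqrt{M_v}+wQL+wE+1\le P_h/2$. Pool unit $j$ moves to $v_0$ if $j<J_v$ and to $v_1$ otherwise, and descends from there.

\paragraph{Tokens.} Let $\Delta_{a,v}$ be the number of units from the pool of an ancestor $a$ that reach $v$, and let $\Delta'_{a,v}$ of them continue to $v_0$. Both are determined by $J_a$. The definition of descent gives $\Delta_{a,v}=O(w^2\sqrt{\mu_h})$ and $|\Delta'_{a,v}-\Delta_{a,v}/2|\le\frac12$.

Draw a value from $b_{\Delta_{a,v}}$, subtract $\Delta'_{a,v}$, and replace the result by $0$ if it exceeds $Q/2$ in absolute value. Since $Q^2/\Delta_{a,v}=\Omega(w^{16})$, the replacement has probability at most $2^{-w^4}$. The resulting law $\zeta_{a,v}$ is admissible. Take the corresponding $\xi$ from Lemma~\ref{moments}. Let $e_{v,a}=1$ if $u_{v,a}<\lfloor2^{4w}(\frac12+\xi(d_{v,a}))\rfloor$, and $e_{v,a}=0$ otherwise. The batch for $a$ moves to $v_0$ if $e_{v,a}=1$ and to $v_1$ otherwise. From there each token follows its own path.

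\medskip
The value $J_a$ depends only on cells of $a$, so there is no recursion. {\it The bucket of any unit can be found with $O(1)$ probes.} Let $k_v\le w^{27}$ be the number of tokens that enter $v$ from above. The number of units under $v$ is $M_v+\sum_a\Delta_{a,v}+k_v$.

\begin{lemma}\label{options}
Let $v$ be an internal node of height $h$. Fix the cells of its proper ancestors and the path bits used above $v$, and suppose that $N$ units lie under $v$. Let $X$ be an integer with $|X-N/2|\le w\sqrt{\mu_h}$. Let $C$ be the number of ways to set the cells of $v$, and the next path bits of the $k_v$ entering tokens, so that exactly $X$ units lie under $v_0$. Then
\[
\Omega_v\,2^{k_v}\,b_N(X)\lesssim C .
\]
\end{lemma}

\begin{proof}
The number of units under $v_0$ is
\begin{equation}\label{left}
x(r_v)+\sum_a(Qd_{v,a}+Ee_{v,a})+\sum_a\Delta'_{a,v}+(\mbox{number of entering tokens that turn left}).
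\end{equation}
Choose the settings uniformly at random. Up to negligible relative losses from rounding, the probability that (\ref{left}) equals $X$ is at least the value at $X-\sum_a\Delta'_{a,v}$ of the convolution of $\nu$, the laws $\alpha_a$, and $b_{k_v}$. By Lemma~\ref{wide}, and the bound on the replacement probabilities, this value is within $2\cdot2^{-D}$ of the value at $X$ of the convolution of $b_{M_v}$, the laws $b_{\Delta_{a,v}}$, and $b_{k_v}$. That convolution is $b_N$. Since $N=\Theta(\mu_h)$, we have $b_N(X)\ge2^{-O(w^2)}$, so the additive error is less than $\eps\,b_N(X)$.
\end{proof}

\section{Representing typical sets}

We now prove the following.

\begin{proposition}\label{typical}
Under the assumptions of Section~\ref{sec:units}, the typical sets have a numbered dictionary of volume at most $\frac{m^n}{n!}\exp(2n^2/m+O(1/w))$.
\end{proposition}

The value $n_0$ remains fixed until the end of the proof. We first describe a wasteful representation, and then recover the waste.

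\subsection{Bucket tables}

Bucket $i$ contains $\kappa_i=M_i$ fixed units. Give it a {\it slot\/} for every other unit that can land in it. The slot is {\it active\/} if the unit does land there. The number of slots is
\[
s_i\le\sum_{h\ge1}\lceil P_h/2^{h-1}\rceil+w^{27}=O(w^2\sqrt\mu).
\]
Number the slots from $1$ so that they form at most $w^{28}$ {\it runs\/}: one run for each pool, in order of index, and one for each token. Within a run, the active slots form an interval whose endpoints can be found with $O(1)$ probes.

The {\it table\/} of bucket $i$ is a sorted list of $K_i=\kappa_i+s_i$ distinct keys from the bucket, which we identify with $[V]$. Each position is labelled by $0$ or by a slot, and every slot occurs once. The positions labelled $0$ belong, in order, to the fixed units. The keys of the fixed units and active slots will be exactly the keys of $S$ in the bucket. The other keys are {\it dummies}.

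Split each key into its {\it low bit\/} and its {\it high part\/} in $[V/2]$. Writing $K=K_i$, we represent the table by four items.
\begin{enumerate}
\item The high parts. If $d$ of them occur twice, we store the $K-d$ distinct ones by Lemma~\ref{small} and their multiplicities by Lemma~\ref{seq}. Over all $d$, the volume is
\[
\lesssim\sum_d\frac{(V/2)^{K-d}}{(K-d)!}\binom{K-d}{d}\le\frac{(V/2)^K}{K!}\,e^{2K^2/V}.
\]
\item The labels, stored by Corollary~\ref{labels}.
\item The low bits of the keys of the slots.
\item The low bits of the keys of the fixed units. We call this the {\it donor string\/} of the bucket.
\end{enumerate}
The total volume is $\lesssim e^{2K_i^2/V}V^{K_i}/\kappa_i!$. The reserve gets a table of the same kind, with $n_0$ fixed units of its own and no slots. There are now $n$ units, and we give them distinct numbers in $[n]$.

To answer $\Num(x)$, look up the high part of $x$ in its table. This gives at most two positions. For each, read the label and the low bit, and check whether the corresponding unit lies in this bucket. Return the number of the unit that matches, or $-1$ if none does. To answer $\Key(j)$, find the bucket of unit $j$, locate its position from the labels, and read the key. Both operations take $O(1)$ probes.

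Finally, every non-fixed unit has a {\it ballast\/} cell with range $[\Lambda]$, where $\Lambda=\lfloor V/\mu\rfloor$. Ballast says nothing about $S$. It gives the encoder about as many choices for an active slot as for an inactive one.

\subsection{The choices of the encoder}

Given a typical set $S$, the encoder visits the tree in preorder and performs steps $1,\ldots,T$, where $T$ does not depend on $S$. At step $j$ it takes one of $C_j$ {\it options}.

An internal node $v$ is one step. The options are the settings counted in Lemma~\ref{options}, with $X=|S\cap I_{v_0}|$. By induction, every node $v$ then has exactly $|S\cap I_v|$ units under it.

Bucket $i$ has one step for each slot, in order. Let $c$ be the number of keys of $S$ in the bucket that have not yet been given to a slot.
\begin{itemize}
\item For an active slot, choose one of these $c$ keys and a value for the unit's ballast. There are $c\Lambda$ options.
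\item For an inactive slot, choose a dummy key. Its low bit is arbitrary. Its high part is one of the first $V/2-K_i$ values not used by a key of $S$ in the bucket or by an earlier dummy. There are $V-2K_i$ options.
\end{itemize}
After the last slot, the remaining $\kappa_i$ keys go to the fixed units, and the table is {\it complete}. Every sequence of options sets each cell once and gives a correct representation of $S$.

Section~\ref{sec:store} adds one integer $y_j$ for each step. The {\it base\/} consists of these integers and everything described so far, {\it except the donor strings}. A {\it feature\/} is a bit that can be computed with $O(1)$ probes to the base. An integer is {\it simple\/} if it has $w^{O(1)}$ bits, each given by a formula of size $w^{O(1)}$ in features. The formulas must not depend on $S$, and {\it these exponents must not depend on $\beta$}. The number of probes for a feature may depend on $\beta$.

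\begin{lemma}\label{rank}
The options of each step can be ordered so that $C_j$, and the rank $z_j\in[C_j]$ of the option taken, are simple.
\end{lemma}

\begin{proof}
Consider an internal node $v$. Write an option as $(\omega_1,\ldots,\omega_s,r_v)$ and use lexicographic order. Here there is one $\omega_i$ for each pair $(d_{v,a},u_{v,a})$, and one for the path bit of each token owned by a proper ancestor. If the token does not enter $v$, its $\omega_i$ has only one value. Thus $s\le w^{28}$.

Associate monomials in two variables $U,W$ with the values of $\omega_i$. A pair gets $U^{d_{v,a}}W^{Ee_{v,a}}$. A token gets $W$ if it enters $v$ and turns left, and $1$ otherwise. Let $F_i^=$ be the monomial of the value taken. Let $F_i^<$ and $F_i$ be the sums of the monomials over the smaller values and over all values. Their degrees are at most $L+E$, and the bits of their coefficients are features.

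Write $\prod_iF_i^==U^{p_0}W^{q_0}$. Let ${\cal L}$ be the linear functional that maps $U^pW^q$ to the number of values $r$ with
\[
x(r)=x(r_v)+Q(p_0-p)+(q_0-q).
\]
Only $w^{O(1)}$ pairs of differences $p_0-p$, $q_0-q$ can occur, and for each pair this number is a function of $r_v$ alone. By (\ref{left}),
\[
C_j={\cal L}(F_1\cdots F_s),\qquad
z_j=\sum_i{\cal L}(F_1^=\cdots F_{i-1}^=F_i^<F_{i+1}\cdots F_s)+|\{r<r_v:x(r)=x(r_v)\}|.
\]
Both are simple.

Now consider a slot whose key is at position $p$ of the table, counting from $0$. The value $c$ is $\kappa_i$ plus the number of active slots from this one onwards. If the slot is active, the rank of its key among the $c$ candidates is
\[
p-(\mbox{number of earlier or inactive slots at positions before }p).
\]
If it is inactive, let $y$ be its high part and $q$ the number of distinct smaller high parts in the table. The rank of $y$ among the unused values is
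\[
y-q+(\mbox{number of later inactive slots at positions before }p).
\]
Each count is a sum over the runs, and each run contributes a term that is found with $O(1)$ probes by Corollary~\ref{labels}. The ballast and the slot's low bit are read directly. No donor string is read.
\end{proof}

The numbers $C_j$ depend on $S$ and on earlier choices. We next show that a potential function absorbs this variation. Define
\[
g_h(N)=\frac{N!}{(2^hV/\Lambda)^N},\qquad\mbox{so that}\qquad
\frac{g_h(N)}{g_{h-1}(X)\,g_{h-1}(N-X)}=b_N(X).
\]
Just before step $j$, call a node {\it open\/} if it is the root of a maximal unvisited subtree, or a bucket whose slots are being processed. At most $H+1$ nodes are open. Put $N_v=|S\cap I_v|$, except that $N_v=c$ for the bucket in progress. With $h_v$ denoting the height of $v$, let
\[
\Phi_j=\prod_{v\ \mathrm{open}}2^{k_vh_v}\,\frac{g_{h_v}(N_v)}{g_{h_v}(M_v)}.
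\]
Then $\Phi_1=\Phi_{T+1}=1$. We also define constants that do not depend on $S$:
\[
\lambda_j=\begin{cases}
\Omega_v\,2^{A_vE(h-1)}\,\dfrac{g_h(M_v)}{g_{h-1}(M_{v_0})\,g_{h-1}(M_{v_1})}&\mbox{for an internal node $v$ of height $h$,}\\[2ex]
V-2K_i&\mbox{for a slot of bucket $i$.}
\end{cases}
\]

\begin{lemma}\label{potential}
For every typical $S$ and every sequence of options:
\begin{enumerate}
\item[(a)] $\lambda_j\Phi_j\lesssim C_j\Phi_{j+1}$.
\item[(b)] $|\lg\Phi_j|$ and $|\lg\lambda_j|$ are $w^{O(1)}$.
\item[(c)] For some $l=w^{O(1)}$ there are simple integers $Z_j=(1\pm\eps)2^l\Phi_j$, for $1<j\le T$, such that $Z_j$ is determined before the option of step $j-1$ is chosen.
\end{enumerate}
The exponents do not depend on $\beta$.
\end{lemma}

\begin{proof}
(a) At an internal node, $k_{v_0}+k_{v_1}=k_v+A_vE$. Hence $\Phi_{j+1}/\Phi_j=\lambda_j/(\Omega_v2^{k_v}b_N(X))$, and Lemma~\ref{options} applies. At an active slot, $\Phi_{j+1}/\Phi_j=V/(c\Lambda)$, so $C_j\Phi_{j+1}=V\Phi_j$. At an inactive slot, $\Phi_{j+1}=\Phi_j$ and $C_j=\lambda_j$. When a bucket is completed we have $c=M_v$, so its factor has become $1$.

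(b) Let $v$ have height $h$, and put $\rho=2^hV/\Lambda$. Then $\rho=\mu_h+O(1)$, because $n^2=O(m)$. We have $g_h(N_v)/g_h(M_v)=G(N_v-M_v)$, where
\[
G(z)=\frac{\Gamma(M_v+z+1)}{\Gamma(M_v+1)\,\rho^z}.
\]
By typicality and (\ref{static}), $|N_v-M_v|\le w^3\sqrt{\mu_h}$. On the complex disc $|z|\le2w^3\sqrt{\mu_h}$, the logarithmic derivative of $G$ is $\psi(M_v+z+1)-\ln\rho=O(w^3/\sqrt{\mu_h})$. Thus $|\ln G|=O(w^6)$ on this disc, which bounds $|\lg\Phi_j|$. The bound on $|\lg\lambda_j|$ follows from the identity in (a) and $2^{-O(w^2)}\le b_N(X)\le1$.

(c) Take the Taylor polynomial of $G$ of degree $w^7$, with coefficients rounded to $w^9$ binary places. By Cauchy's estimate, it approximates $G(N_v-M_v)$ with relative error at most $\eps/w^2$. Multiply these approximations over the open nodes, multiply by $2^{l+\sum_vk_vh_v}$, and round down. For large enough $l=w^{O(1)}$, this gives $Z_j$.

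The numbers $k_v$ and $N_v$ are simple, so $Z_j$ is simple. It depends only on the $N_v$ and on $\sum_vk_vh_v$. The option of the preceding step affects neither: at an internal node it changes $k_{v_0}$ and $k_{v_1}$, but not their sum.
\end{proof}

\subsection{Storing data in the choices}\label{sec:store}

Put $Z_1=Z_{T+1}=1$. Let $\theta_1=\theta_{T+1}=1$, and let $\theta_j=2^l$ otherwise. Choose $\ell=w^{O(1)}$ so large that $2^\ell$ exceeds $Z_j/\eps$ and $2^l\lambda_j/\eps$ for all $j$. By Lemma~\ref{potential}, there are integers $Y_j$, independent of $S$ and of the options, such that
\begin{equation}\label{room}
Y_j\lesssim\frac{2^\ell\theta_j}{\theta_{j+1}\lambda_j}\qquad\mbox{and}\qquad Z_j\lceil2^\ell/Z_{j+1}\rceil\le C_jY_j .
\end{equation}

Suppose that just before each step $j$, the encoder is handed an arbitrary {\it target\/} $t_j\in[2^\ell]$. With $t_0=0$, it computes
\[
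p_j=Z_j\lfloor t_j/Z_{j+1}\rfloor+(t_{j-1}\bmod Z_j).
\]
This is possible because $Z_{j+1}$ is already determined. By (\ref{room}), $p_j<C_jY_j$. The encoder takes the option of rank $z_j=p_j\bmod C_j$ and stores $y_j=\lfloor p_j/C_j\rfloor\in[Y_j]$ in the base. Then $p_j=y_jC_j+z_j$ and, with $p_{T+1}=0$,
\[
t_j=Z_{j+1}\lfloor p_j/Z_j\rfloor+(p_{j+1}\bmod Z_{j+1}).
\]
By Lemmas~\ref{rank} and~\ref{potential}, $t_j$ is simple. So each bit of $t_j$ equals $f(x)$, where $f$ is a fixed formula of size $w^{O(1)}$ and $x$ is a list of features of the final base.

Apply Lemma~\ref{aik} to each of these formulas, and give each one its own block of donor bits, as long as the output of its $F$. The blocks for step $j$ come from the last table completed before step $j$. For the steps up to the completion of the first bucket, they come from the reserve.

We check that there are enough donor bits. A step needs at most $w^{c_0}$ of them, where $c_0$ does not depend on $\beta$. A donor string serves at most $H+\max_is_i=O(w^2\sqrt\mu)$ steps, and has length at least $\mu/2$. So $\beta=\max\{100,2c_0+10\}$ suffices.

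We now specify the targets. Each bit of $t_j$ is $\mathrm{Dec}(t)$, where $t$ is its block. The block is known before step $j$, so this definition is not circular. When the encoder has finished, $f(x)=\mathrm{Dec}(t)$ holds for each formula. By Lemma~\ref{aik} there is a string $y$, {\it one bit shorter than $t$}, with $F(x,y)=t$. We store $y$ in place of $t$. Donor bits that belong to no block are stored as they are.

A bit of a replaced block depends on at most four bits, each of which is a stored bit or a feature. Features read only the base, which is stored directly. So any donor bit can be recovered with $O(1)$ probes, and both queries still take $O(1)$ probes.

\begin{proof}[Proof of Proposition~\ref{typical}]
Combine all stored items by Lemma~\ref{combine}(a). Let $\kappa=\sum_i\kappa_i$, and let
\[
\Omega=\prod_{v\ \mathrm{internal}}\Omega_v\,2^{A_vE(h_v-1)}
\]
be the number of settings of the routing cells. Up to a factor $1+O(2^{-w})$, the routing cells, the ballast and the tables of the buckets have volume at most
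\[
\Omega\,\Lambda^{n'-\kappa}\prod_i\frac{V^{K_i}}{\kappa_i!}\,e^{2K_i^2/V}.
\]
Step $j$ adds the integer $y_j$ and removes $\ell$ bits. By (\ref{room}), the steps together divide the volume by $\prod_j\lambda_j$, up to a similar factor. This product telescopes:
\[
\prod_j\lambda_j=\Omega\,\frac{g_H(n')}{\prod_ig_0(\kappa_i)}\prod_i(V-2K_i)^{s_i}
=\Omega\,\Lambda^{n'-\kappa}\,\frac{n'!}{(2^HV)^{n'}}\prod_i\frac{V^{\kappa_i}(V-2K_i)^{s_i}}{\kappa_i!}.
\]
Including the reserve, the volume is therefore at most $1+O(2^{-w})$ times
\[
\frac{V^{n_0}}{n_0!}\cdot\frac{(2^HV)^{n'}}{n'!}\cdot e^{2n_0^2/V}\prod_ie^{2K_i^2/V}(1-2K_i/V)^{-s_i}.
\]
We have $n_0,K_i\le(1+1/w)\mu$, and $s_i\le\mu/w$, and $(2^H+1)\mu^2/V=n^2/m$. So everything after the two fractions amounts to at most $\exp(2n^2/m+O(1/w))$. Finally, take the union over $n_0$ by Lemma~\ref{combine}(b). By the binomial theorem, the products of the two fractions sum to at most $m^n/n!$.
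\end{proof}

\section{Representing all sets}

Atypical sets are so rare that we can waste $O(w)$ bits on them. We first give a dictionary with that much redundancy. By the Chernoff--Hoeffding bound for sampling without replacement \cite{Hoe}, a random $n$-element set violates the typicality condition on a given interval with probability at most $2e^{-w^2/3}$.

\begin{lemma}\label{crude}
If $n^2\le200m$, the $n$-element subsets of $[m]$ have a numbered dictionary of volume $2^{O(w)}\binom mn$.
\end{lemma}

\begin{proof}
In this range $m^n/n!=O(\binom mn)$. If $n<w^{\beta+1}$, use Lemma~\ref{small}. Otherwise round $m$ as in Section~\ref{sec:units}. A random permutation of $[m]$ makes a given set typical with probability at least $\frac12$. By a union bound, there is a list of $n(w+1)+1$ permutations that contains a suitable one for every set. Build this list into the query algorithm. Store the index of a suitable permutation, and store the permuted set by Proposition~\ref{typical}.
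\end{proof}

\begin{theorem}\label{main}
Let $m\ge n^2$. In the cell probe model with $\lceil\lg m\rceil$-bit words, the $n$-element subsets of $[m]$ have a deterministic numbered dictionary that uses
\[
\left\lceil\lg\binom mn+\frac{3.7\,n^2}{m}+O\!\left(\frac1{\lg m}\right)\right\rceil
\]
bits. The space is at most $\B(n,m)+4$ bits, and at most $\B(n,m)+1$ bits if $m\ge4n^2$.
\end{theorem}

\begin{proof}
We show that volume $\frac{m^n}{n!}\exp(2n^2/m+O(1/w))$ suffices. For $n<w^{\beta+1}$ this follows from Lemma~\ref{small}. Otherwise round $m$ as before, and use Proposition~\ref{typical} for the typical sets.

We split each atypical set into two parts and store a numbered dictionary for each part. A query consults both, and the numbers in the second part are shifted by the size of the first. There are two cases.

Suppose that some bucket, or the reserve, contains more than $10\mu$ keys. Record which one, and store $k=\lceil10\mu\rceil$ of its keys by Lemma~\ref{small}. Store the other $n-k$ keys by Lemma~\ref{crude}. The volume of this case is at most
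\[
2^{O(w)}\,\frac{V^k}{k!}\binom m{n-k}\le2^{O(w)}\,\frac{(1.1\mu)^k}{k!}\binom mn\le2^{O(w)-k}\binom mn .
\]

Otherwise, record an interval $I$ on which typicality fails, and the number $N=|S\cap I|$. We have $\sqrt m\le|I|\le m/2$ and $N\le10n|I|/m$. Hence $N^2\le100|I|$ and $(n-N)^2\le2(m-|I|)$. So Lemma~\ref{crude} applies both to $S\cap I$ in the universe $I$ and to $S\setminus I$ in its complement, with word sizes $\Theta(w)$. Summing over the fewer than $2n$ intervals and over the atypical values of $N$, the volume is at most
\[
2^{O(w)}\sum_{I,N}\binom{|I|}N\binom{m-|I|}{n-N}\le2^{O(w)}e^{-w^2/3}\binom mn .
\]

Each case has volume $O(1/w)\cdot m^n/n!$, so Lemma~\ref{combine}(b) gives the claimed volume. To finish, note that
\[
\frac{m^n}{n!}\le\binom mn\exp\!\left(\frac{n^2}{2m}+O(1/w)\right)\qquad\mbox{and}\qquad\frac52\lg e<3.7 .
\]
For large $w$, the excess over $\lg\binom mn$ inside the ceiling is less than $4$, and it is less than $1$ if $m\ge4n^2$. For bounded $w$, we use $\B(n,m)$ bits and read all of them.
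\end{proof}

\section{Extensions and optimality}

\subsection{Keys with values}

\begin{corollary}\label{values}
Let $m\ge4n^2$ and $\sigma\le m^{O(1)}$. A set of $n$ keys from $[m]$, each with a value in $[\sigma]$, can be stored in $\lceil\lg\binom mn+n\lg\sigma\rceil+1$ bits. Given $x$, one can return its value, or report that it is absent, with $O(1)$ probes in the worst case.
\end{corollary}

\begin{proof}
Store the value of $x$ in entry $\Num(x)$ of an array of length $n$. Combine the $n$ entries with the representation of Theorem~\ref{main} by Lemma~\ref{combine}(a). The volume is multiplied by $(1+O(n\eps))\sigma^n$, so its logarithm still exceeds $\lg\binom mn+n\lg\sigma$ by less than $1$ for large $w$. Bounded $w$ is handled as before.
\end{proof}

\subsection{Optimality considerations}

When $n^2=o(m)$, Theorem~\ref{main} uses $\lceil\lg\binom mn+o(1)\rceil$ bits. This is exactly $\B(n,m)$, unless $\lg\binom mn$ is an integer or lies within $o(1)$ below one. In particular, for $m\ge4n^2$, no cell probe lower bound can show that constant-time membership requires two redundant bits.

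The freedom to choose the numbering is essential. For polynomial universes, constant-time $\Select$ in sorted order requires redundancy $n/(\lg n)^{O(1)}$. This follows from the lower bound of P\u{a}tra\c{s}cu and Viola \cite{PV}; see also Liang and Zhou \cite{LZ}. Thus almost all of the redundancy of an indexable dictionary pays for the sorted order. Membership and two-way indexing together cost at most one bit.

\section{Conclusions}

We have shown that, for $m\ge4n^2$, a set can be stored within one bit of the information-theoretic minimum while supporting membership, numbering and value retrieval with $O(1)$ probes in the worst case. The query algorithm is non-uniform, and we have not attempted to bound the preprocessing time.

We leave three questions open.
\begin{enumerate}
\item Is constant redundancy possible with constant query time for all $m\ge2n$? Our proof uses the fact that binomial laws add under convolution. For dense sets the splits are hypergeometric, and the tokens no longer act independently.
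\item Can the last bit be removed for all large $m$?
\item Can the same space be achieved on the word RAM, given small lookup tables that do not depend on the set?
\end{enumerate}

\end{document}
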